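\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calN}{\mathcal N}
\newcommand{\calT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\II}{\mathbf I}
\newcommand{\JJ}{\mathbf J}
\newcommand{\AX}{\textup{(A)}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title{All Hausdorff gaps can be isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that under the Proper Forcing Axiom there is only one $(\omega_1,\omega_1)$-gap in $\mathcal P(\omega)/\mathrm{Fin}$: up to equivalence, any gap is carried onto any other by a permutation of $\omega$. This is the counterpart for gaps of Baumgartner's theorem on $\aleph_1$-dense sets of reals and of the Abraham--Shelah theorem on Aronszajn trees. It is a special case of a complete classification of countable families of $\aleph_1$-generated P-ideals on $\omega$. The consistency of the classification requires no large cardinals. Martin's Axiom does not suffice: from a construction scheme we obtain a model of it with $2^{\aleph_1}$ pairwise non-isomorphic gaps.
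\end{abstract}

\maketitle

\section{Introduction}

Uncountable sets of reals, Aronszajn trees and Hausdorff's $(\omega_1,\omega_1)$-gaps \cite{Haus} are three of the basic structures of size $\aleph_1$. For the first two, the Proper Forcing Axiom (PFA) gives an isomorphism theorem. Any two $\aleph_1$-dense sets of reals are isomorphic, by the work of Baumgartner \cite{Baum}, and any two normal Aronszajn trees are isomorphic on a club of levels, by the work of Abraham and Shelah \cite{AS85}. Neither statement follows from Martin's Axiom (MA) \cite{AS81,AS85}. For trees, the difference between the two axioms has recently been analyzed further in \cite{MT,Pol}.

Gaps behave in many ways like Aronszajn trees \cite{AT}. Following this analogy, Lopez and Todorcevic \cite{LT} built a Souslin tree and a fillable gap from a capturing construction scheme, and separated two classes of fillable gaps, the S-gaps and the T-gaps. Other dividing lines among gaps and towers were drawn in \cite{AS04,Hir,BC}, and Borodulin-Nadzieja and Chodounsk\'y \cite{BC} proposed developing a structure theory for towers. On the positive side, $\mathrm{MA}_{\aleph_1}$ implies that every gap and every $\omega_1$-tower satisfies Hausdorff's condition on a cofinal set of indices (see \cite{BC,Sch}). To our knowledge, however, no isomorphism theorem for gaps was available. We prove one here.

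By a \emph{gap} we always mean an $(\omega_1,\omega_1)$-gap. Two gaps are \emph{equivalent} if their corresponding halves generate the same ideals. We call them \emph{isomorphic} if some permutation of $\omega$ maps one to a gap equivalent to the other. The same terms apply to towers.

\begin{theo}\label{gaps}
Assume PFA. Then any two $(\omega_1,\omega_1)$-gaps are isomorphic, and any two $\omega_1$-towers are isomorphic.
\end{theo}

The theorem is an instance of a general classification. A \emph{system} is a sequence $\II=(I_v)_{v\in\Lambda}$ of $\aleph_1$-generated P-ideals on $\omega$, where $\emptyset\ne\Lambda\subseteq\omega$. In Section~\ref{sec.forks} we attach to $\II$ a set $\Phi(\II)$ of finite objects, its \emph{forks}. They record how the open subsets of $\omega^*=\beta\omega\setminus\omega$ given by the ideals touch each other.

\begin{theo}\label{main}
Assume PFA, and let $\II$ and $\JJ$ be systems with the same index set. Then $\II$ embeds into $\JJ$ if and only if $\Phi(\II)\subseteq\Phi(\JJ)$, and $\II$ is isomorphic to $\JJ$ if and only if $\Phi(\II)=\Phi(\JJ)$. In particular:
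\begin{enumerate}
\item For each $n$ there are only finitely many isomorphism types of systems of $n$ ideals.
\item Two systems are isomorphic whenever all their corresponding finite subsystems are.
\item A system of pairwise orthogonal ideals generated by $\omega_1$-towers is determined up to isomorphism by the graph of those $\{u,v\}$ for which $I_u$ and $I_v$ form a gap.
\end{enumerate}
\end{theo}

\begin{theo}\label{consistency}
If ZFC is consistent, then so is ZFC together with the conclusions of Theorems~\ref{gaps} and~\ref{main}.
\end{theo}

As for sets of reals and for trees, MA is too weak. The examples are weighted versions of the T-gap of \cite{LT}.

\begin{theo}\label{ma}
There is a model of $\mathrm{MA}+2^{\aleph_0}=\aleph_2$ with $2^{\aleph_1}$ gaps whose left halves generate pairwise non-isomorphic ideals.
\end{theo}

The obstacle to Theorem~\ref{gaps} is one of counting. A permutation preserves the sizes of the finite sets $a_\alpha\setminus a_{\alpha'}$ and $a_\alpha\cap b_{\alpha'}$ for $\alpha<\alpha'$, and for this reason two gaps cannot in general be matched level by level (Remark~\ref{levels}). We avoid the obstacle in two steps. The Schr\"oder--Bernstein argument lets us construct embeddings instead of isomorphisms, so that only inequalities between these sizes are needed. We then match level $\alpha$ of the source with a much higher level $\beta$ of the target. When two conditions are amalgamated, $\beta$ can be chosen after the finite sets associated with $\alpha$ are known, and so that there is room for them.

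The forcing tools are classical. We use the club method of \cite{Baum,ARS}, side conditions in the style of Todorcevic \cite{T85}, and the method of \cite{AS81} for forcing MA while preserving a given property.

\section{Preliminaries}

We identify a finite set of ordinals with its increasing enumeration, and write $x<y$ if all elements of $x$ lie below all elements of $y$. Unless stated otherwise, a \emph{model} is a countable elementary submodel of $H(\theta)$ for a sufficiently large regular $\theta$.

\subsection{Gaps and ideals}
All ideals on $\omega$ contain the finite sets, and $\mathcal P(\omega)$ counts as an ideal. An ideal is a \emph{P-ideal} if each of its countable subsets has a $\subseteq^*$-upper bound in it. It is \emph{$\aleph_1$-generated} if it has a cofinal subset of size at most $\aleph_1$. An \emph{$\omega_1$-tower} is an $\omega_1$-sequence of subsets of $\omega$ that is strictly increasing modulo finite. Thus an $\aleph_1$-generated P-ideal is generated, modulo finite, either by one set or by an $\omega_1$-tower.

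Ideals $I$ and $J$ are \emph{orthogonal} if $I\cap J=\mathrm{Fin}$. They are \emph{separated} if some $c\subseteq\omega$ almost contains every member of $I$ and is almost disjoint from every member of $J$. Two $\subseteq^*$-increasing $\omega_1$-sequences form a \emph{gap} if their ideals are orthogonal and not separated. In that case both ideals are generated by $\omega_1$-towers.

\begin{defi}
An \emph{embedding} of $(I_v)_{v\in\Lambda}$ into $(J_v)_{v\in\Lambda}$ is an injection $g:\omega\to\omega$ such that
$$e\in I_v\iff g[e]\in J_v\qquad(e\subseteq\omega,\ v\in\Lambda).$$
An \emph{isomorphism} is a bijective embedding.
\end{defi}

\begin{prop}\label{sb}
Two systems that embed into each other are isomorphic.
\end{prop}

\begin{proof}
Let $g$ embed $\II$ into $\JJ$ and let $h$ embed $\JJ$ into $\II$. The proof of the Schr\"oder--Bernstein theorem gives a set $X$ and a permutation $\pi$ that agrees with $g$ on $X$ and with $h^{-1}$ on $\omega\setminus X$. The equivalence $e\in I_v\iff\pi[e]\in J_v$ holds for subsets of $X$ and for subsets of $\omega\setminus X$. Hence it holds for all $e$.
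\end{proof}

\subsection{Small sets}
Let $C\subseteq\omega_1$ be a club. A finite $u\subseteq\omega_1$ is \emph{$C$-separated} if for every $\eta\in u$ there is $\gamma\in C$ with $u\cap\eta\subseteq\gamma\le\eta$. A set $\calA\subseteq[\omega_1]^n$ is \emph{small} if for some club $C$ it has no $C$-separated member. Otherwise it is \emph{large}. Note that $[\omega_1]^n$ is large, also for $n=0$, and that a countable union of small sets is small. For $n\ge1$ the \emph{sections} of $\calA$ are the sets
$$\calA_\xi=\{w:\{\xi\}<w\text{ and }\{\xi\}\cup w\in\calA\}.$$

\begin{prop}\label{fubini}
For $n\ge1$, a set $\calA\subseteq[\omega_1]^n$ is small if and only if all but countably many of its sections are small. Consequently, smallness is absolute between transitive models of ZFC with the same $\omega_1$.
\end{prop}

\begin{proof}
If $C$ witnesses that $\calA$ is small and $\xi\ge\min C$, then $C\setminus(\xi+1)$ is a witness for $\calA_\xi$. Conversely, if $C_\xi$ is a witness for $\calA_\xi$ whenever $\xi\ge\xi_0$, then the part above $\xi_0$ of the diagonal intersection of these clubs is a witness for $\calA$. Absoluteness follows by induction on $n$.
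\end{proof}

\subsection{A forcing axiom}
We isolate the consequence of PFA that will be used. A \emph{poset of pairs} is a partial order whose conditions have the form $(f,x)$, where $f$ is hereditarily finite and $x$ is a finite subset of $\omega_1$ of even size.

\begin{defi}\label{accc}
A poset of pairs $\QQ$ is \emph{wide} if for some $f$ the set $\{u\in[\omega_1]^2:(f,u)\in\QQ\}$ is large.

It is \emph{almost ccc} if the following holds. Suppose that $f$, $x$, $k\ge1$ and $\calA\subseteq[\omega_1]^{2k}$ are such that $x<u$ and $(f,x\cup u)\in\QQ$ for all $u\in\calA$. Then there is $\gamma<\omega_1$ such that, for all $u\in\calA$ outside a small set, there is $w\in\calA$ with $w\subseteq\gamma$ for which $(f,x\cup w)$ and $(f,x\cup u)$ have a common extension of the form $(f',x\cup w\cup u)$.
\end{defi}

A set of conditions is \emph{directed} if any two of its members have a common extension in it. Our axiom is the following.
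\begin{itemize}
\item[\AX] Every wide almost ccc poset of pairs has an uncountable directed subset.
\end{itemize}
In Section~\ref{sec.axiom} we show that \AX\ follows from PFA and is consistent relative to ZFC.

\begin{prop}\label{bounding}
\AX\ implies $\mathfrak b>\omega_1$.
\end{prop}

\begin{proof}
It is enough to bound a $<^*$-increasing sequence $(g_\alpha)_{\alpha<\omega_1}$ in $\omega^\omega$. Consider the poset of pairs $(f,x)$ with $f\in\omega^{<\omega}$ and $|f|\ge|x|$. Let $(f',x')\le(f,x)$ if $f'\supseteq f$, $x'\supseteq x$ and $f'(i)>g_\alpha(i)$ for $\alpha\in x$ and $|f|\le i<|f'|$. This poset is wide. It is almost ccc because, in Definition~\ref{accc}, any $w<u$ admit the required common extension. An uncountable directed set yields a total function that dominates uncountably many $g_\alpha$, and hence all of them.
\end{proof}

\subsection{Construction schemes}\label{schemes}
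This subsection is used only in Section~\ref{sec.ma}. A \emph{construction scheme} \cite{T17,CGT} is a family $\calF$ of finite subsets of $\omega_1$, each with a rank in $\omega$. We need the following of its properties, in which the integers $m_k$, $n_k\ge2$ and $r_k$ depend only on $k$.
\begin{enumerate}
\item Each finite subset of $\omega_1$ is contained in a member of $\calF$.
\item Members of rank $k$ have size $m_k$, and $m_0=1$.
\item If $E,F\in\calF$ have the same rank, then $E\cap F$ is an initial segment of both.
\item A member $F$ of rank $k>0$ is the union of members $F_i$ $(i<n_k)$ of rank $k-1$. These form a $\Delta$-system whose root $R(F)$ has size $r_k$, and
$R(F)<F_0\setminus R(F)<\dots<F_{n_k-1}\setminus R(F)$.
\end{enumerate}

Call two nonempty finite sets $x<y$ \emph{aligned at $k$} if $x\subseteq F_0\setminus R(F)$ and $y\subseteq F_1\setminus R(F)$ for some $F\in\calF$ of rank $k$. Call them \emph{aligned} if this holds for some $k$. Under $\diamondsuit$ there is a capturing construction scheme \cite{T17,CGT}. Capturing, applied to $\Delta$-systems with empty root, gives:
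\begin{itemize}
\item[$(*)$] Every uncountable family of pairwise disjoint nonempty finite subsets of $\omega_1$ has two aligned members.
\end{itemize}

By (1), (2) and (4), each $\alpha$ lies in a member $F$ of any given rank $k$. For $k>0$ we follow \cite{CGT} and put $\Xi_\alpha(k)=i$ if $\alpha\in F_i\setminus R(F)$, and $\Xi_\alpha(k)=-1$ if $\alpha\in R(F)$. By (3) this does not depend on $F$. The next fact is standard.

\begin{prop}\label{xi}
Suppose that $\alpha<\beta$ lie in a common member of rank $k$. If $l>k$ and $\Xi_\alpha(l)\ge0$, then $\Xi_\beta(l)=\Xi_\alpha(l)$.
\end{prop}

\begin{proof}
Take $F$ of rank $l$ and $i$ with $\beta\in F_i$. By (4) there is $E\subseteq F_i$ of rank $k$ with $\beta\in E$, and $\alpha\in E$ by (3). Since $\alpha\notin R(F)$ and $R(F)$ is an initial segment of $F$, both ordinals lie in $F_i\setminus R(F)$.
\end{proof}

\section{Forks}\label{sec.forks}

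Fix a system $\II=(I_v)_{v\in\Lambda}$. For $e\subseteq\omega$ let $e^*$ be the corresponding clopen subset of $\omega^*$, and put $U_v=\bigcup_{e\in I_v}e^*$. By compactness, $e\in I_v$ if and only if $e^*\subseteq U_v$.

A \emph{pattern} is a finite partial function $S$ from $\Lambda$ to $2$, and a \emph{word} is a finite sequence of patterns. We identify a pattern with a word of length one. Let
$$Z_S=\{z\in\omega^*:(\forall v\in\dom S)\ (z\in U_v\iff S(v)=1)\}.$$
For closed $F\subseteq\omega^*$ define closed sets $K(s;F)$ by recursion on the word $s$:
$$K(\emptyset;F)=F,\qquad K(S\cat s;F)=\overline{Z_S\cap K(s;F)}.$$
Thus $K(s\cat t;F)=K(s;K(t;F))$. We write $K(s)$ for $K(s;\omega^*)$.

\begin{defi}
A \emph{fork} is a triple $(r,s,t)$ of words. We let $\Phi(\II)$ be the set of forks $(r,s,t)$ such that
$$K\bigl(r;K(s)\cap K(t)\bigr)\ne\emptyset.$$
\end{defi}

Whether a fork belongs to $\Phi(\II)$ depends only on the finitely many ideals that it mentions.

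\begin{prop}\label{forks}
The following hold in ZFC.
\begin{enumerate}
\item If $\II$ embeds into $\JJ$, then $\Phi(\II)\subseteq\Phi(\JJ)$.
\item For a fixed finite $\Lambda$ there are only finitely many possible sets $\Phi(\II)$.
\item If the $I_v$ are pairwise orthogonal and generated by $\omega_1$-towers, then $\Phi(\II)$ is determined by the graph of non-separated pairs.
\end{enumerate}
\end{prop}

\begin{proof}
(1) An embedding induces a continuous map $\omega^*\to\omega^*$ that sends each $Z_S$ of $\II$ into the corresponding set of $\JJ$. By induction the same is true of the sets $K(r;K(s)\cap K(t))$.

(2) Each $Z_S$ is the union of the finitely many $Z_T$ with $T\supseteq S$ total, and closure commutes with finite unions. So it suffices to consider total patterns. Since $K(S\cat S;F)=K(S;F)$, consecutive repetitions in a word may be deleted. If $Z_S$ meets $\overline{Z_T}$, then $S\le T$ pointwise, because the $U_v$ are open. Hence $\Phi(\II)$ is determined by those of its members whose three words are strictly increasing sequences of total patterns. There are finitely many such forks.

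(3) We may assume that $\Lambda$ is finite and that all patterns are total. The nonempty $Z_S$ are then the sets $U_v$ and the closed set $Z=\omega^*\setminus\bigcup_vU_v$. The set $\partial_v=\overline{U_v}\setminus U_v$ is contained in $Z$, and it is nonempty because $U_v$ is not compact. Consider the list
$$\emptyset,\quad\omega^*,\quad Z,\quad\overline{U_v},\quad\partial_v,\quad\partial_u\cap\partial_v\ \ (u\ne v).$$
The operation $F\mapsto Z\cap F$ sends $\omega^*$ to $Z$ and $\overline{U_v}$ to $\partial_v$, and fixes the other entries. The operation $F\mapsto\overline{U_v\cap F}$ sends $\omega^*$ and $\overline{U_v}$ to $\overline{U_v}$, and the other entries to $\emptyset$. So each $K(s)$ is an entry of one of the first five kinds. The intersection of two such entries is again on the list, and therefore so is $K(r;K(s)\cap K(t))$. The entry obtained depends only on the fork. Finally, $\partial_u\cap\partial_v=\overline{U_u}\cap\overline{U_v}$ is empty exactly when $I_u$ and $I_v$ are separated.
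\end{proof}

In the rest of this section we assume $\mathfrak b>\omega_1$. Our aim is to find generators for $\II$ from which the forks can be read off.

For closed $F\subseteq\omega^*$ let $\calN(F)=\{e\subseteq\omega:e^*\cap F=\emptyset\}$. A \emph{P-set} is a closed set $F$ for which $\calN(F)$ is a P-ideal. Clopen sets and the sets $\omega^*\setminus U_v$ are P-sets. So is the intersection of two P-sets, since $\calN(F\cap F')$ is generated by $\calN(F)\cup\calN(F')$.

\begin{prop}\label{psets}
If $F$ is a P-set, then so is $K(s;F)$ for every word $s$.
\end{prop}

\begin{proof}
It suffices to treat a single pattern $S$. The set $\bigcap_{S(v)=1}U_v$ is a union of at most $\aleph_1$ clopen sets. Hence $Z_S\cap F$ is a union of P-sets $F_\alpha$ $(\alpha<\omega_1)$, and $\calN(K(S;F))=\bigcap_\alpha\calN(F_\alpha)$. Let $e_n$ $(n<\omega)$ belong to this ideal. Choose $c_\alpha\in\calN(F_\alpha)$ and $g_\alpha\in\omega^\omega$ with $e_n\setminus g_\alpha(n)\subseteq c_\alpha$ for all $n$. If $g$ eventually dominates every $g_\alpha$, then $\bigcup_n(e_n\setminus g(n))$ lies in every $\calN(F_\alpha)$ and almost contains every $e_n$.
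\end{proof}

For a sequence $a=(a_v)_{v\in\Lambda}$ of subsets of $\omega$ and a pattern $S$ put
$$a[S]=\{i\in\omega:(\forall v\in\dom S)\ (i\in a_v\iff S(v)=1)\}.$$

\begin{prop}\label{approx}
For every model $M$ containing $\II$ there is $a=(a_v)_{v\in\Lambda}$ such that for all patterns $S$ and all P-sets $F\in M$,
\begin{equation}\label{eq.approx}
Z_S\cap F=\emptyset\iff a[S]^*\cap F=\emptyset.
\end{equation}
Moreover, $a_v\in I_v$, and $e\subseteq^*a_v$ for all $e\in I_v\cap M$.
\end{prop}

\begin{proof}
List as $(S_i,F_i)_{i<\omega}$ the pairs consisting of a pattern and a P-set in $M$ with $Z_{S_i}\cap F_i=\emptyset$.

Fix $n$. Each $z\in\omega^*$ has a clopen neighborhood $W_z$ that misses every $F_i$ with $i\le n$ and $z\notin F_i$. By compactness there are a finite partition of $\omega$ into sets $e_j$ and points $z_j$ with $e_j^*\subseteq W_{z_j}$. Put $a^n_v=\bigcup\{e_j:z_j\in U_v\}$. Then
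$$a^n[S_i]=\bigcup\{e_j:z_j\in Z_{S_i}\}\in\calN(F_i)\qquad(i\le n).$$

Choose $c_i\in\calN(F_i)$ almost containing $a^n[S_i]$ for all $n\ge i$. Next choose $k_0<k_1<\cdots$ with $a^n[S_i]\setminus k_n\subseteq c_i$ for $i\le n$, and let
$$a_v=\bigcup_n\bigl(a^n_v\cap[k_n,k_{n+1})\bigr).$$
Then $a[S_i]\setminus k_i\subseteq c_i$. This proves the forward implication in \eqref{eq.approx}.

Applied to $S=\{(v,1)\}$ and $F=\omega^*\setminus U_v$, this implication gives $a_v\in I_v$. Applied to $S=\{(v,0)\}$ and $F=e^*$, it gives $e\subseteq^*a_v$ for $e\in I_v\cap M$. So for points $z\in\omega^*\cap M$ we have $z\in U_v$ if and only if $z\in a_v^*$. If $F\in M$ and $Z_S\cap F$ is nonempty, then it has a point in $M$, and that point lies in $a[S]^*\cap F$.
\end{proof}

By recursion on $\xi<\omega_1$ choose a model $M_\xi$ that contains $\II$ and all $M_\eta$ and $a^\eta$ with $\eta<\xi$. Then choose $a^\xi$ for $M_\xi$ as in Proposition~\ref{approx}. We call $(a^\xi)_{\xi<\omega_1}$ a \emph{presentation} of $\II$. Since $I_v$ is $\aleph_1$-generated, the union of the $M_\xi$ includes a cofinal subset of $I_v$. Therefore
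\begin{equation}\label{eq.cofinal}
a^\xi_v\in I_v,\text{ and each }e\in I_v\text{ satisfies }e\subseteq^*a^\xi_v\text{ for all large enough }\xi.
\end{equation}
In particular, each $z\in Z_S$ lies in $a^\xi[S]^*$ for all large enough $\xi$.

For $\sigma=\{\xi_0<\dots<\xi_{k-1}\}$ and a word $s=(S_0,\dots,S_{k-1})$ put
$$a^\sigma[s]=\bigcap_{l<k}a^{\xi_l}[S_l],$$
where the empty intersection is $\omega$.

\begin{prop}\label{cells}
Let $(r,s,t)$ be a fork and let $\sigma\in[\omega_1]^{|r|}$.
\begin{enumerate}
\item $(r,s,t)\in\Phi(\II)$ if and only if $a^\sigma[r]^*\cap K(s)\cap K(t)\ne\emptyset$. In particular, $a^\sigma[r]$ is infinite if and only if $(r,\emptyset,\emptyset)\in\Phi(\II)$.
\item If $(r,s,t)\notin\Phi(\II)$, then there is $c\subseteq\omega$ such that the sets
$$(a^\sigma[r]\cap a^{\sigma'}[s])\setminus c\qquad\text{and}\qquad a^\sigma[r]\cap a^{\sigma''}[t]\cap c$$
are finite for all $\sigma',\sigma''>\sigma$ of sizes $|s|$ and $|t|$.
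\end{enumerate}
\end{prop}

\begin{proof}
We first show the following for every word $q$ and every $\rho\in[\omega_1\setminus\xi]^{|q|}$. If $e\subseteq\omega$ and a P-set $F$ belong to $M_\xi$, then
\begin{equation}\label{eq.cells}
(e\cap a^\rho[q])^*\cap F=\emptyset\iff e^*\cap K(q;F)=\emptyset.
\end{equation}
This is trivial for the empty word. Suppose that $q=q'\cat S$ and $\rho=\rho'\cup\{\eta\}$ with $\eta=\max\rho$. The set $d=e\cap a^{\rho'}[q']$ belongs to $M_\eta$. By \eqref{eq.approx}, the left side of \eqref{eq.cells} is equivalent to $Z_S\cap d^*\cap F=\emptyset$. As $d^*$ is open, this says that $d^*\cap K(S;F)=\emptyset$. Now apply the induction hypothesis to $q'$ and $K(S;F)$, which is a P-set in $M_\xi$ by Proposition~\ref{psets}.

Part (1) is the case $\xi=0$, $e=\omega$, $F=K(s)\cap K(t)$. For (2) let $\xi$ be least with $\sigma\subseteq\xi$, and let $d=a^\sigma[r]\in M_\xi$. By (1), the compact sets $d^*\cap K(s)$ and $d^*\cap K(t)$ are disjoint. Choose $c\in M_\xi$ such that $c^*$ contains the first and misses the second. Apply \eqref{eq.cells} with $F=\omega^*$ to $e=d\setminus c$ and to $e=d\cap c$.
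\end{proof}

The next proposition applies to arbitrary subsets of $\omega$, whether or not they belong to some $M_\xi$. For $u\in[\omega_1]^n$ and $L\subseteq n$, let $u|L$ consist of the elements of $u$ whose positions are in $L$.

\begin{prop}\label{positive}
Let $L\subseteq n$ and let $s$ be a word of length $|L|$.
\begin{enumerate}
\item If $c^*\cap K(s)\ne\emptyset$, then $c\cap a^{u|L}[s]$ is infinite for all $u\in[\omega_1]^n$ outside a small set.
\item If $\calB\subseteq[\omega_1]^n$ is large and
$$W=\bigl\{i\in\omega:\{u\in\calB:i\in a^{u|L}[s]\}\text{ is large}\bigr\},$$
then $K(s)\subseteq W^*$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We use induction on $n$ and Proposition~\ref{fubini}. The case $n=0$ is clear. If $0\notin L$, every section of the exceptional set is small by the induction hypothesis. If $0\in L$, write $s=S\cat s'$ and pick $z\in c^*\cap Z_S\cap K(s')$. For all large enough $\xi$ we have $z\in(c\cap a^\xi[S])^*\cap K(s')$, so the section at $\xi$ is small by the induction hypothesis.

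(2) Let $c=\omega\setminus W$. The set of $u\in\calB$ with $c\cap a^{u|L}[s]\ne\emptyset$ is a countable union of small sets. So $c\cap a^{u|L}[s]$ is empty for a large set of $u$, and $c^*\cap K(s)=\emptyset$ by (1).
\end{proof}

\section{Embeddings}

This section contains the main argument.

\begin{theo}\label{embedding}
Assume \AX. If $\II$ and $\JJ$ are systems indexed by $\Lambda$ and $\Phi(\II)\subseteq\Phi(\JJ)$, then $\II$ embeds into $\JJ$.
\end{theo}

\begin{proof}
By Proposition~\ref{bounding} we may fix presentations $(a^\xi)$ of $\II$ and $(b^\xi)$ of $\JJ$. In this proof the sets $K(s)$ are always computed for $\JJ$.

Let $x=\{\alpha_0<\beta_0<\dots<\alpha_{m-1}<\beta_{m-1}\}$. We call the $(\alpha_l,\beta_l)$ the \emph{pairs} of $x$ and the $\alpha_l$ its \emph{left ends}. For a word $s$ of length $m$ put
$$A^x[s]=a^{\{\alpha_0,\dots,\alpha_{m-1}\}}[s],\qquad B^x[s]=b^{\{\beta_0,\dots,\beta_{m-1}\}}[s].$$
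An integer $i'$ is an \emph{$x$-match} for an integer $i$ if
$$i\in a^{\alpha_l}_v\iff i'\in b^{\beta_l}_v\qquad(l<m,\ v\in\Lambda\cap m).$$

Let $\QQ$ consist of all $(f,x)$ such that $x\subseteq\omega_1$ is finite of even size, $f\in\omega^{<\omega}$ is injective, $|f|\ge|x|$, and every $i\ge|f|$ has infinitely many $x$-matches. Put $(f',x')\le(f,x)$ if
\begin{enumerate}
\item $f'\supseteq f$ and every pair of $x$ is a pair of $x'$;
\item $f'(i)$ is an $x$-match for $i$ whenever $|f|\le i<|f'|$.
\end{enumerate}
This relation is transitive, because under (1) every $x'$-match is an $x$-match.

If $A^x[s]$ is infinite then so is $B^x[s]$, by Proposition~\ref{cells}(1) and $\Phi(\II)\subseteq\Phi(\JJ)$. The sets $A^x[s]$, for words $s$ whose patterns have domain $\Lambda\cap m$, form a finite partition of $\omega$. So all but finitely many integers have infinitely many $x$-matches, and for each $x$,
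\begin{equation}\label{eq.long}
(f,x)\in\QQ\quad\text{for every sufficiently long injective }f.
\end{equation}
As there are only countably many $f$, it follows that $\QQ$ is wide.

\begin{claim}\label{key}
$\QQ$ is almost ccc.
\end{claim}

\begin{proof}
Let $f$, $x$, $k$ and $\calA$ be as in Definition~\ref{accc}. Let $m_0$ be the number of pairs of $x$. All patterns below have domain $\Lambda\cap(m_0+k)$. The \emph{type} of an integer $i$ over a set $y$ of even size is the unique word $s$ with $i\in A^y[s]$. If $w\in\calA$ and $i$ has types $r$ and $s$ over $x$ and $w$, then the $(x\cup w)$-matches for $i$ are exactly the elements of $B^x[r]\cap B^w[s]$.

Let $R$ be the finite set of triples $\tau=(r,s,t)$ of words of lengths $m_0$, $k$, $k$. For $j\le k$ write $s=s_{<j}\cat s_{\ge j}$ with $|s_{<j}|=j$, and let
$$\tau^j=(r\cat s_{<j},\ s_{\ge j},\ t).$$
Suppose that $\tau^j\notin\Phi(\II)$ and that $\sigma>x$ has size $j$. Apply Proposition~\ref{cells}(2) to the fork $\tau^j$ and to the left ends of $x$ followed by $\sigma$, and call the resulting set $c(\sigma,\tau)$.

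For $w\in\calA$ let $\sigma_j(w)$ consist of the first $j$ left ends of $w$. Fix an integer $n(w)\ge|f|$ such that
\begin{equation}\label{eq.nw}
(A^x[r]\cap A^w[s])\setminus c(\sigma_j(w),\tau)\subseteq n(w)
\end{equation}
for all $j\le k$ and all $\tau=(r,s,t)\in R$ with $\tau^j\notin\Phi(\II)$.

Let $N$ be a model containing all the objects introduced so far, and let $\gamma=N\cap\omega_1$. The union of the small subsets of $[\omega_1]^{2k}$ that belong to $N$ is small. Fix $u\in\calA$ outside this union, and note that $\min u\ge\gamma$. We shall find $w\in\calA$ with $w\subseteq\gamma$ and an injection $g:\omega\to\omega$ extending $f$ such that, for all $i\ge|f|$,
\begin{equation}\label{eq.match}
g(i)\text{ is both an }(x\cup w)\text{-match and an }(x\cup u)\text{-match for }i.
\end{equation}
This suffices, since by \eqref{eq.long} the pair $(g\restriction n,\,x\cup w\cup u)$ is then the required common extension for large $n$.

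For $\sigma\subseteq\gamma$ of size $j\le k$ with $\sigma>x$, let $E(\sigma)$ be the union of $n(u)$ and of the sets
$$A^x[r]\cap a^\sigma[s_{<j}]\cap A^u[t]\cap c(\sigma,\tau),$$
where $\tau=(r,s,t)\in R$ and $\tau^j\notin\Phi(\II)$. By Proposition~\ref{cells}(2), $E(\sigma)$ is finite. It has the following property.
\begin{itemize}
\item[$(\dagger)$] Let $w\in\calA$ satisfy $n(w)=n(u)$ and $\sigma_j(w)=\sigma$. If $i\notin E(\sigma)$ and $\tau$ is the triple of types of $i$ over $x$, $w$ and $u$, then $\tau^j\in\Phi(\JJ)$.
\end{itemize}
Indeed, otherwise $\tau^j\notin\Phi(\II)$. Since $i\ge n(w)$, \eqref{eq.nw} gives $i\in c(\sigma,\tau)$, and then $i\in E(\sigma)$.

We choose the elements of $w$ one at a time. Given $y\subseteq\gamma$ with $|y|\le2k$, call $(g,\calB)$ \emph{suitable over $y$} if:
\begin{itemize}
\item $g$ is a finite partial injection from $\omega$ to $\omega$ extending $f$;
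\item $\calB\in N$ is a large subset of $[\omega_1]^{2k-|y|}$;
\item for each $z\in\calB$ we have $y<z$, the set $w=y\cup z$ lies in $\calA$, $n(w)=n(u)$, and \eqref{eq.match} holds for all $i\in\dom g\setminus\dom f$.
\end{itemize}
If $(g,\calB)$ is suitable over $y$ and $|y|<2k$, then by Proposition~\ref{fubini} and elementarity there is $\xi<\gamma$ such that $\calB_\xi$ is large. The pair $(g,\calB_\xi)$ is then suitable over $y\cup\{\xi\}$. We refer to this as \emph{choosing the next ordinal}.

By recursion on $j\le k$ we construct $y_j=\{\alpha_0<\beta_0<\dots<\alpha_{j-1}<\beta_{j-1}\}$ and a pair $(g,\calB)$ suitable over $y_j$ such that
$$E(\{\alpha_0,\dots,\alpha_{j-1}\})\subseteq\dom g.$$

\emph{The start.} Since $(f,x\cup u)\in\QQ$, we can extend $f$ to an injection $g$ with domain $E(\emptyset)$ whose new values are $(x\cup u)$-matches. Let $\calB$ be the set of $w\in\calA$ such that $n(w)=n(u)$ and these new values are also $(x\cup w)$-matches. Then $\calB\in N$ and $u\in\calB$. So $\calB$ is large, and $(g,\calB)$ is suitable over $\emptyset$.

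\emph{The step from $j<k$ to $j+1$.} Choose the next ordinal $\alpha_j$. The finite set $E(\{\alpha_0,\dots,\alpha_j\})$ is now determined, while $\beta_j$ is still free: the members of the current set $\calB$ have the form
$$z=\{\beta_j<\alpha_{j+1}<\dots<\beta_{k-1}\}.$$
We show that any integer $i\notin\dom g$ can be added to the domain of $g$, at the cost of shrinking $\calB$.

Let $r$ and $t$ be the types of $i$ over $x$ and $u$. Replace $\calB$ by a large subset in $N$ on which the type of $i$ over $y_j\cup\{\alpha_j\}\cup z$ has a constant value $s$. Since $i\notin E(\{\alpha_0,\dots,\alpha_{j-1}\})$, property $(\dagger)$ gives $(r\cat s_{<j},s_{\ge j},t)\in\Phi(\JJ)$. Put $d=B^x[r]\cap B^{y_j}[s_{<j}]$. By Proposition~\ref{cells}(1),
$$d^*\cap K(s_{\ge j})\cap K(t)\ne\emptyset.$$
For an integer $i'$ let
$$\calB(i')=\bigl\{z\in\calB:i'\in b^{\{\beta_j,\dots,\beta_{k-1}\}}[s_{\ge j}]\bigr\},$$
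and let $W$ be the set of $i'$ for which $\calB(i')$ is large. By Proposition~\ref{positive}(2), $K(s_{\ge j})\subseteq W^*$. Hence $(d\cap W)^*$ meets $K(t)$. By Proposition~\ref{positive}(1), the set of $u'\in[\omega_1]^{2k}$ for which $d\cap W\cap B^{u'}[t]$ is finite is small. This set belongs to $N$, because $d$ and $W$ do. By the choice of $u$, the set $d\cap W\cap B^u[t]$ is infinite. Pick $i'$ in it outside the range of $g$, put $g(i)=i'$, and replace $\calB$ by $\calB(i')$. For every $w=y_j\cup\{\alpha_j\}\cup z$ with $z\in\calB(i')$ we have
$$i'\in B^x[r]\cap B^w[s]\cap B^u[t],$$
so the new pair is suitable over $y_j\cup\{\alpha_j\}$.

After finitely many repetitions, $\dom g$ includes $E(\{\alpha_0,\dots,\alpha_j\})$. Choose the next ordinal $\beta_j$. This completes the step.

\emph{The end.} Let $w=y_k$, so that $w\in\calA$ and $w\subseteq\gamma$. Suppose that $i\notin\dom g$ has types $r$, $s$, $t$ over $x$, $w$, $u$. By $(\dagger)$ we have $(r\cat s,\emptyset,t)\in\Phi(\JJ)$, that is, $K(r\cat s\cat t)\ne\emptyset$. Since $x<w<u$, Proposition~\ref{cells}(1) shows that $B^x[r]\cap B^w[s]\cap B^u[t]$ is infinite. Thus $g$ extends to an injection on all of $\omega$ satisfying \eqref{eq.match}.
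\end{proof}

By \AX\ there is an uncountable directed $G\subseteq\QQ$. Uncountably many pairs occur in its conditions, and distinct ones are disjoint. By directedness, $G$ contains conditions with arbitrarily many pairs. Hence $g=\bigcup\{f:(f,x)\in G\}$ is an injection defined on all of $\omega$.

Let $(\alpha,\beta)$ occur in $G$ and let $v\in\Lambda$. Take $(f,x)\in G$ such that $(\alpha,\beta)$ is a pair of $x$ and $x$ has more than $v$ pairs. Then $g(i)$ is an $x$-match for every $i\ge|f|$, so
$$g^{-1}[b^\beta_v]=^*a^\alpha_v.$$
Both $\alpha$ and $\beta$ can be taken arbitrarily large. By \eqref{eq.cofinal}, $e\in I_v$ if and only if $g[e]\in J_v$. So $g$ is an embedding.
\end{proof}

\section{The forcing axiom}\label{sec.axiom}

We now prove that \AX\ follows from PFA and can be forced without large cardinals. One poset serves both purposes. As in \cite{T85}, its side conditions are built from transitive collapses of models, so that the iteration preserves $\aleph_2$.

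Call a poset $\PP$ \emph{symmetric} if the following holds. Let $N$ and $N'$ be models containing $\PP$, let $h:N\to N'$ be an isomorphism with $h(\PP)=\PP$, and let $p\in\PP\cap N$. Then some common extension of $p$ and $h(p)$ is generic for $N$ and $N'$ and forces
$$q\in\dot G\iff h(q)\in\dot G\qquad\text{for all }q\in\PP\cap N.$$
Shelah's $\aleph_2$-properness isomorphism condition ($\aleph_2$-p.i.c.) asks for this only for certain triples $N,N',h$, so symmetric posets satisfy it. We use the following theorem \cite[Chapter VIII, \S2]{Sh}: under CH, a countable support iteration of length at most $\omega_2$ of proper $\aleph_2$-p.i.c.\ posets is proper and has the $\aleph_2$-chain condition.

\begin{prop}\label{poset}
Let $\QQ$ be a wide almost ccc poset of pairs. There is a proper symmetric poset of size at most $2^{\aleph_1}$ that adds an uncountable directed subset of $\QQ$. Moreover, PFA implies \AX.
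\end{prop}

\begin{proof}
Let $\calT$ be the set of transitive collapses of countable elementary submodels of $H(\omega_2)$. For $T\in\calT$ let $\delta_T=\omega_1^T$. Write $T<T'$ if $T\in T'$ and $T$ is countable in $T'$. This relation is transitive and implies $\delta_T<\delta_{T'}$. Say that $T$ \emph{accepts} a club $C\subseteq\omega_1$ if $C$ includes a closed unbounded subset of $\delta_T$ that belongs to $T$. This depends only on $C\cap\delta_T$ and implies $\delta_T\in C$. The clubs accepted by $T$ are closed under finite intersections and under passing to larger clubs.

For a model $N$ let $\delta_N=N\cap\omega_1$, let $T_N$ be the collapse of $N\cap H(\omega_2)$, and let $C_N$ be the intersection of all clubs of $\omega_1$ in $N$. The collapsing map fixes hereditarily countable sets and sends $E\subseteq\omega_1$ to $E\cap\delta_N$. Hence $T<T_N$ if and only if $T\in N$. Also, $T_N$ accepts $C$ if and only if $C\supseteq E\cap\delta_N$ for some club $E\in N$.

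Let $\PP$ consist of all $p=(f_p,x_p,B_p,\Gamma_p)$ such that:
\begin{enumerate}
\item $(f_p,x_p)\in\QQ$.
\item $B_p\subseteq\omega_1$ is finite, and $|x_p\cap\gamma|$ is even for all $\gamma\in B_p$.
\item $\Gamma_p$ is a function from a finite $<$-chain in $\calT$ to the clubs of $\omega_1$.
\item If $T<T'$ are in $\dom\Gamma_p$, then $T'$ accepts $\Gamma_p(T)$.
\item If $\xi<\eta$ are in $x_p$, then $\xi<\delta_T\le\eta$ for some $T\in\dom\Gamma_p$.
\end{enumerate}
Put $q\le p$ if $(f_q,x_q)\le(f_p,x_p)$, $B_q\supseteq B_p$, $\dom\Gamma_q\supseteq\dom\Gamma_p$, and $\Gamma_q(T)\subseteq\Gamma_p(T)$ for all $T\in\dom\Gamma_p$.

Say that $p$ \emph{marks} $N$ if $\delta_N\in B_p$, $T_N\in\dom\Gamma_p$ and $\Gamma_p(T_N)\subseteq C_N$. In that case every extension of $p$ marks $N$, and
\begin{equation}\label{eq.accept}
\text{every }T\ge T_N\text{ in }\dom\Gamma_p\text{ accepts every club in }N.
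\end{equation}
Any $p\in\PP\cap N$ has an extension that marks $N$: add $\delta_N$ to $B_p$ and $(T_N,C_N)$ to $\Gamma_p$. So the next claim shows that $\PP$ is proper.

\begin{claim}\label{generic}
If $\QQ,\PP\in N$ and $p$ marks $N$, then $p$ is $(N,\PP)$-generic.
\end{claim}

\begin{proof}
Let $D\in N$ be dense open. Since marking persists under extension, it suffices to assume $p\in D$ and to find $q\in D\cap N$ compatible with $p$. Put
$$\delta=\delta_N,\qquad x=x_p\cap\delta,\qquad u=x_p\setminus\delta,\qquad d=\{T\in\dom\Gamma_p:T<T_N\}.$$
Then $d\in N$, and $x$ and $u$ have even size by (2). By (4), (5) and $\delta\in C_N$, the set $u$ is $C_N$-separated. So $u$ lies in no small set belonging to $N$. By (4) there is a club $E\in N$ with $E\cap\delta\subseteq\Gamma_p(T)$ for all $T\in d$.

Let $D'$ be the set of $q\in D$ such that:
\begin{itemize}
\item $f_q=f_p$, $B_q\supseteq B_p\cap\delta$, and $x_q=x\cup w$ for some $w>x$ of size $|u|$;
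\item $d$ is an initial segment of $\dom\Gamma_q$, and all other members of $\dom\Gamma_q$ accept $E$.
\end{itemize}
Then $D'\in N$, and $p\in D'$ by \eqref{eq.accept}. Apply Definition~\ref{accc} inside $N$ to $\calA=\{x_q\setminus x:q\in D'\}$. The set $u$ avoids the exceptional small set. So there are $w\in\calA\cap N$ and a common extension $(f',x\cup w\cup u)$ of $(f_p,x\cup w)$ and $(f_p,x\cup u)$. (If $u=\emptyset$, take $w=\emptyset$ and $f'=f_p$.) Choose $q\in D'\cap N$ with $x_q=x\cup w$.

Define $\Gamma$ on $\dom\Gamma_p\cup\dom\Gamma_q$ by taking $\Gamma_p(T)\cap\Gamma_q(T)$ for $T\in d$, and the only available value otherwise. We check that
$$(f',\ x\cup w\cup u,\ B_p\cup B_q,\ \Gamma)$$
is a condition. It then extends both $p$ and $q$.

Clause (2) holds for $\gamma<\delta$ because such a $\gamma$ is in $B_q$. It holds for $\gamma\ge\delta$ because such a $\gamma$ is in $B_p$ and $|w|$ is even. Clause (3) holds since $d$ is an initial segment of $\dom\Gamma_q$ and all members of $\dom\Gamma_q$ are below $T_N$.

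For (4), let $T<T'$ be in $\dom\Gamma$. If $T'\in d$, then $T'$ accepts both $\Gamma_p(T)$ and $\Gamma_q(T)$. If $T'\in\dom\Gamma_q\setminus d$, then $T'$ accepts $\Gamma_q(T)$ and $E$. As $\delta_{T'}<\delta$, it also accepts $\Gamma_p(T)$ when $T\in d$. If $T'\ge T_N$, then $T'$ accepts $\Gamma_p(T)$ when this is defined, and it accepts every value of $\Gamma_q$ by \eqref{eq.accept}.

In (5) the only new case is $\xi\in w$, $\eta\in u$, and there $T_N$ is a witness.
\end{proof}

\begin{claim}\label{symmetric}
$\PP$ is symmetric.
\end{claim}

\begin{proof}
Let $N$, $N'$, $h$ and $p$ be given. By elementarity each of the two models contains a wide almost ccc poset from which $\PP$ is defined, so Claim~\ref{generic} applies to both. We have $T_N=T_{N'}$ and $\delta_N=\delta_{N'}$. The map $h$ fixes hereditarily countable sets, and $h(C)\cap\delta_N=C\cap\delta_N$ for clubs $C\in N$. So for $q\in\PP\cap N$, the condition $h(q)$ is obtained from $q$ by replacing each $\Gamma_q(T)$ with $h(\Gamma_q(T))$.

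Obtain $p^+$ from $p$ by adding $\delta_N$ to $B_p$ and $(T_N,C_N\cap C_{N'})$ to $\Gamma_p$. Then $p^+$ marks both models and so is generic for both. Suppose that $p'\le p^+$ and $p'\le q$, where $q\in\PP\cap N$. For each $T\in\dom\Gamma_q$ replace $\Gamma_{p'}(T)$ by $\Gamma_{p'}(T)\cap h(\Gamma_q(T))$. The result still satisfies (4). Indeed, let $T'>T$ be in $\dom\Gamma_{p'}$. If $T'<T_N$, then $T'$ accepts $h(\Gamma_q(T))$ because it accepts $\Gamma_q(T)$. If $T'\ge T_N$, use \eqref{eq.accept} for $N'$.

Thus $p'$ is compatible with $h(q)$. It follows that $p^+$ forces $q\in\dot G\Rightarrow h(q)\in\dot G$, and the converse is proved in the same way. Taking $p'=p^+$ and $q=p$, we also obtain an extension of $p^+$ below $h(p)$.
\end{proof}

Take a continuous $\in$-chain $(N_\xi)_{\xi<\omega_1}$ of models containing $\QQ$ and $\PP$. As $\QQ$ is wide, there are $(f,\{\alpha,\beta\})\in\QQ$ and $\xi$ with $\delta_{N_0}\le\alpha<\delta_{N_\xi}\le\beta$. Then
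$$p_0=\bigl(f,\ \{\alpha,\beta\},\ \{\delta_{N_0}\},\ \{(T_{N_0},C_{N_0}),(T_{N_\xi},C_{N_\xi})\}\bigr)$$
is a condition that marks $N_0$. It forces that $\bigcup_{p\in\dot G}x_p$, which is an element of $N_0[\dot G]$, is not included in $N_0[\dot G]\cap\omega_1=\delta_{N_0}$. So it forces this union to be uncountable. Hence each set
$$D_\eta=\{p\le p_0:x_p\not\subseteq\eta\}\qquad(\eta<\omega_1)$$
is predense below $p_0$. If a filter $G$ meets every $D_\eta$, then $\{(f_p,x_p):p\in G\}$ is an uncountable directed subset of $\QQ$.

The proofs of the two claims apply equally to the restriction of $\PP$ below $p_0$, so this restriction is the required poset. Under PFA a filter meeting every $D_\eta$ exists, which gives \AX.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{gaps} and~\ref{main}]
By Proposition~\ref{poset} it is enough to assume \AX. The criterion for embeddability is Theorem~\ref{embedding} together with Proposition~\ref{forks}(1). The criterion for isomorphism follows by Proposition~\ref{sb}. Statements (1) and (3) of Theorem~\ref{main} now follow from Proposition~\ref{forks}. Statement (2) holds because each fork mentions only finitely many ideals. Theorem~\ref{gaps} is (3) for a single edge and for a single vertex.
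\end{proof}

\begin{proof}[Proof of Theorem~\ref{consistency}]
The preceding proof used only \AX, so we force \AX. Start with GCH and build a countable support iteration of length $\omega_2$. At each stage a bookkeeping function proposes a poset of pairs. If it is wide and almost ccc, we force with the poset of Proposition~\ref{poset}. Otherwise we force trivially.

By Shelah's theorem the iteration is proper and has the $\aleph_2$-chain condition. By induction and the usual count of names, each initial segment has a dense subset of size at most $\aleph_2$ and forces $2^{\aleph_1}=\aleph_2$. A poset of pairs is coded by a subset of $\omega_1$. So the bookkeeping can be arranged to propose every poset of pairs of the final model at some stage.

Let $\QQ$ be wide and almost ccc in the final model. Smallness is absolute by Proposition~\ref{fubini}, and the exceptional set in Definition~\ref{accc} is defined absolutely from $\QQ$, $f$, $x$, $\calA$ and $\gamma$. Hence $\QQ$ was wide and almost ccc at the stage at which it was proposed, and an uncountable directed subset was added then.
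\end{proof}

\section{PFA vs MA}\label{sec.ma}

In this section we prove Theorem~\ref{ma}. Fix a construction scheme $\calF$, and recall $(*)$ and $\Xi$ from Section~\ref{schemes}. For a real number $\lambda>1$ let
\begin{align*}
X^\lambda&=\{(k,\varepsilon,i)\in\omega\times2\times\omega:k\ge1,\ i<\lambda^k\},\\
a^\lambda_\alpha&=\{(k,\varepsilon,i)\in X^\lambda:\Xi_\alpha(k)\ge0,\ \varepsilon\equiv\Xi_\alpha(k)\bmod2\},\\
b^\lambda_\alpha&=\{(k,\varepsilon,i)\in X^\lambda:\Xi_\alpha(k)\ge0,\ \varepsilon\not\equiv\Xi_\alpha(k)\bmod2\}.
\end{align*}
Up to a finite set, this is the construction of \cite[Section 4]{LT} with each point added at rank $k$ replaced by $\lceil\lambda^k\rceil$ points. We identify $X^\lambda$ with $\omega$. Clearly $a^\lambda_\alpha\cap b^\lambda_\alpha=\emptyset$, and both sequences are $\subseteq^*$-increasing by Proposition~\ref{xi}. Let $I^\lambda$ be the ideal generated by the sets $a^\lambda_\alpha$.

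\begin{prop}\label{many}
Suppose that $\calF$ satisfies $(*)$. Then $(a^\lambda_\alpha,b^\lambda_\alpha)_{\alpha<\omega_1}$ is a gap for every $\lambda>1$. If $\lambda>\mu>1$, then $I^\lambda$ does not embed into $I^\mu$.
\end{prop}

\begin{proof}
Suppose that $c$ separates the two sequences. The finite sets $a^\lambda_\alpha\setminus c$ and $b^\lambda_\alpha\cap c$ are constant on an uncountable set of indices, and $a^\lambda_\alpha\cap b^\lambda_\beta=\emptyset$ for all $\alpha,\beta$ in that set. By $(*)$ the set contains $\alpha<\beta$ such that $\{\alpha\}$ and $\{\beta\}$ are aligned at some $k$. Then $(k,0,0)\in a^\lambda_\alpha\cap b^\lambda_\beta$, a contradiction.

Now suppose that $g$ embeds $I^\lambda$ into $I^\mu$. Then there are an integer $n$ and uncountably many pairwise disjoint triples $\{\alpha<\beta<\gamma\}$ such that
$$|g[a^\lambda_\alpha]\setminus a^\mu_\beta|\le n\qquad\text{and}\qquad|g^{-1}[a^\mu_\beta]\setminus a^\lambda_\gamma|\le n.$$
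Given $k_0$, pass to an uncountable subfamily on which $(\Xi_\alpha(l))_{1\le l\le k_0}$ is constant. By $(*)$, two of its triples $\{\alpha,\beta,\gamma\}<\{\alpha',\beta',\gamma'\}$ are aligned at some $k$. Since $\Xi_\alpha(k)\ne\Xi_{\alpha'}(k)$, we have $k>k_0$.

The set $a^\lambda_\alpha\setminus a^\lambda_{\gamma'}$ contains all points $(k,0,i)$ of $X^\lambda$. With at most $2n$ exceptions, $g$ maps this set into $a^\mu_\beta\setminus a^\mu_{\beta'}$. By Proposition~\ref{xi}, all points of the latter set have first coordinate at most $k$. Therefore
$$\lambda^k\le2n+k\lceil\mu^k\rceil.$$
This is false when $k_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ma}]
Start with a model of GCH and $\diamondsuit$, and fix a construction scheme satisfying $(*)$. We force $\mathrm{MA}+2^{\aleph_0}=\aleph_2$ while preserving $(*)$. Since $2^{\aleph_1}=2^{\aleph_0}$ in the extension, Proposition~\ref{many} applied there proves the theorem.

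Call a poset \emph{good} if, for all conditions $p_\xi$ and pairwise disjoint nonempty finite sets $x_\xi\subseteq\omega_1$ $(\xi<\omega_1)$, there are $\xi\ne\eta$ such that $p_\xi,p_\eta$ are compatible and $x_\xi,x_\eta$ are aligned. A good poset is ccc. It also forces $(*)$. Indeed, below a condition forcing that some family is a counterexample, we could choose conditions $p_\xi$ that force pairwise disjoint sets $x_\xi$ into this family.

\begin{claim}
If $(*)$ holds, then a finite support iteration of good posets is good.
\end{claim}

\begin{proof}
We use induction on the length. The trivial poset is good by $(*)$. At a successor step, consider conditions $(p_\xi,\dot q_\xi)\in\PP*\dot\QQ$ and sets $x_\xi$. As $\PP$ is ccc, some condition forces that uncountably many $p_\xi$ are in the generic filter. Apply the goodness of $\dot\QQ$ to these indices in the extension. At a limit step, thin out so that the supports form a $\Delta$-system. Then apply the induction hypothesis to a proper initial segment of the iteration that contains the root.
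\end{proof}

\begin{claim}\label{kill}
If $(*)$ holds and $\PP$ is not good, then some good poset adds an uncountable antichain to $\PP$.
\end{claim}

\begin{proof}
Let $(p_\xi,x_\xi)_{\xi<\omega_1}$ witness that $\PP$ is not good. Let $\mathbb R$ consist of the finite $e\subseteq\omega_1$ for which the sets $x_\xi$ $(\xi\in e)$ are pairwise aligned, ordered by reverse inclusion.

To see that $\mathbb R$ is good, consider conditions $e_\zeta$ and pairwise disjoint nonempty finite sets $y_\zeta$. We may assume that the $e_\zeta$ form a $\Delta$-system with root $e$. Put
$$z_\zeta=y_\zeta\cup\bigcup\{x_\xi:\xi\in e_\zeta\setminus e\}.$$
Each ordinal lies in at most two of these sets, so uncountably many of them are pairwise disjoint. By $(*)$ some $z_\zeta$ and $z_{\zeta'}$ are aligned. Alignment passes to nonempty subsets. Hence $e_\zeta\cup e_{\zeta'}\in\mathbb R$, and $y_\zeta,y_{\zeta'}$ are aligned.

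Since $\mathbb R$ is ccc and contains all singletons, some condition forces the union $H$ of the generic filter to be uncountable. The restriction of $\mathbb R$ below that condition is good, and it forces the conditions $p_\xi$ $(\xi\in H)$ to be pairwise incompatible.
\end{proof}

Now carry out the usual finite support iteration of length $\omega_2$ for MA. At each stage the bookkeeping proposes a poset of size at most $\aleph_1$ together with $\aleph_1$ dense sets. If the poset is good, we force with it. Otherwise we force with the poset of Claim~\ref{kill}. The whole iteration is good, so $(*)$ holds in the final model.

Consider a ccc poset of size at most $\aleph_1$ in the final model, with $\aleph_1$ dense sets. These objects were proposed at some stage. The poset was good at that stage, since otherwise it would have acquired an uncountable antichain. So a filter meeting the dense sets was added. Thus $\mathrm{MA}_{\aleph_1}$ holds, and $2^{\aleph_0}=\aleph_2$.
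\end{proof}

\begin{rem}\label{levels}
In Theorem~\ref{gaps} one cannot ask the permutation to match the two sequences at the same indices, even on an uncountable set. Let $(a_\alpha)_{\alpha<\omega_1}$ be a tower. Suppose that a bijection $\pi:\omega\to\omega\times2$ satisfies $|\pi[a_\alpha]\mathbin{\triangle}(a_\alpha\times2)|\le n$ for all $\alpha$ in an uncountable set $H$. Counting gives $|a_\alpha\setminus a_\beta|\le2n$ for $\alpha<\beta$ in $H$. Take a model $N$ containing $H$ and the tower, and take $\beta\in H\setminus N$. The set of integers that lie in $a_\alpha$ for uncountably many $\alpha\in H$ almost contains every term of the tower. So infinitely many of these integers lie outside $a_\beta$. Pick one, and keep only those $\alpha\in H$ for which $a_\alpha$ contains it. After doing this $2n+1$ times with distinct integers, any remaining $\alpha\in N$ has $|a_\alpha\setminus a_\beta|>2n$, a contradiction.
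\end{rem}

\begin{rem}
Both cardinality restrictions in Theorem~\ref{main} are necessary. Regard a Luzin almost disjoint family, and a family of $\aleph_1$ branches of $2^{<\omega}$, as $\omega_1$-sequences of principal ideals. Their corresponding finite subsystems are isomorphic, but only the second family has two uncountable subfamilies that can be separated. Also, under PFA some tower of length $\omega_2$ generates a maximal ideal, and it is not isomorphic to a copy of itself placed on the even numbers.
\end{rem}

\end{document}
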